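\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cC}{\mathcal C}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cK}{\mathcal K}
\newcommand{\lie}[1]{\mathfrak{#1}}
\newcommand{\dr}{\mathbf d}
\newcommand{\rr}{\rightrightarrows}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}

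\begin{document}
\title{Dirac groupoids and the height of singular foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The height of a singular foliation at a point is the least $n$ for which
a Lie $n$-algebroid induces it near that point. We prove that the heights
of analytic singular foliations in dimension $d$ are exactly
$1,\ldots,\max(1,d-1)$, and that a smooth singular foliation can have
infinite height. We also construct a Poisson groupoid whose Courant
algebroid has a foliation of height $2$. Thus the double of a Dirac
groupoid cannot in general be replaced by a Lie algebroid, even if one
only asks for the same image under the anchor.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Liu, Weinstein and Xu \cite{LWX} introduced Courant algebroids in order to
extend the Drinfeld double to Lie bialgebroids. The double of a Lie
bialgebra is a Lie algebra, whereas a Courant algebroid is a Lie
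$2$-algebroid \cite{Roy}. Jotz Lean \cite{Jotz} showed that a source simply
connected Dirac groupoid is determined by its Dirac bialgebroid, which is
defined by means of such a double. Following \cite{MT}, she suggested
$2$-groupoids as the global counterparts of these doubles.

We ask whether the step from degree $1$ to degree $2$ is forced by the
geometry on the base. For Dirac Lie groups, presymplectic groupoids and
multiplicative distributions, the image of the anchor of the double is also
the image of the anchor of a Lie algebroid. Is this so for every Dirac
groupoid? More generally, can the degree of a higher Lie algebroid be
lowered without changing the vector fields by which it acts?

\medskip

The natural setting for these questions is that of \emph{singular
foliations}, i.e.~locally finitely generated modules of vector fields that
are closed under the Lie bracket \cite{AS}. Androulidakis and Zambon
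\cite[Lemma 1.3]{AZ} found a singular foliation that comes from no Lie
algebroid, because its number of local generators is unbounded. They asked
whether this can also happen locally. Laurent-Gengoux, Lavau and Strobl
\cite{LLS} proved that an analytic singular foliation in dimension $d$ is
locally induced by a Lie $(d+1)$-algebroid, and gave an example that is
induced by no Lie algebroid \emph{of minimal rank}. They also asked whether
every singular foliation is induced by a Lie $\infty$-algebroid, and proved
this for smooth foliations that have a resolution by vector bundles. If
modules of infinite rank are allowed, the answer is always positive
\cite{LL}. Recently Davis, Hung, Ko and Qi \cite{DHKQ} found Lie algebroids
for the vector fields that vanish to a given order at a point. They list
the general realisation problem as open; see also \cite{LLR}.

All these questions concern one invariant. We call \textbf{height} of a
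germ of singular foliation the least $n\geq1$ such that it is induced by a
Lie $n$-algebroid, and we set the height to be $\infty$ if there is no such
$n$. For $n\geq2$ take coordinates $(t,y_1,\ldots,y_n)$ and let $\cF_n$ be
generated by
\begin{equation}\label{Fn}
\xi=\sum_{i=1}^ny_i\partial_{y_i}+y_2\partial_{y_1}+ty_1\partial_{y_2},
\qquad y_iy_j\partial_{y_k},\qquad y_i\partial_t
\qquad(1\leq i,j,k\leq n).
\end{equation}
Our main theorem determines the values that the height takes.

\begin{theorem}\label{main}
\leavevmode
\begin{enumerate}
\item The heights of germs of real or complex analytic singular foliations
in dimension $d$ are exactly the integers $1,\ldots,\max(1,d-1)$.
\item For every $n\geq2$ the polynomial foliation $\cF_n$ has height $n$ at
the origin, whether one allows smooth, analytic or formal Lie
$n$-algebroids.
\item There is a smooth singular foliation on $\R^{14}$, generated by eight
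vector fields, that has infinite height at the origin. Near the origin it
is not even induced by a Lie $\infty$-algebroid of finite rank in each
degree.
\end{enumerate}
\end{theorem}

So for each $n$, Lie $(n+1)$-algebroids induce strictly more singular
foliations than Lie $n$-algebroids, and all of them together do not induce
every smooth one. In particular, every analytic singular foliation comes
locally from a Lie algebroid in dimension $2$, and this fails in dimension
$3$.

Our second theorem shows that the hierarchy is already strict for the
symplectic objects that arise as doubles.

\begin{theorem}\label{main2}
\leavevmode
\begin{enumerate}
\item There is a Poisson groupoid $G\rr\R^{10}$ such that the foliation of
the double $A\oplus A^*$ of its Lie bialgebroid has height $2$ at the
origin. No smooth Lie algebroid induces this foliation near the origin.
\item For every $n\geq2$ there is a germ of analytic symplectic
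NQ-manifold of degree $n$ whose foliation has height $n$.
\end{enumerate}
\end{theorem}

The theorems concern modules of vector fields, and not just partitions into
leaves. We do not claim that the dimensions $10$ and $14$ are optimal.

\subsection*{Methodology and outline of the paper}
Section~\ref{prelim} collects the background.

Section~\ref{lower} proves a lower bound for the height, valid for
algebroids of any rank. The linear part of $\xi$ has the eigenvalues
$1\pm\sqrt t$. Chevalley's construction of replicas \cite{Ch} turns them
into a symmetry of any algebroid that induces $\cF_n$, and this symmetry
changes sign with $\sqrt t$. A Hartogs argument in the deformation complex
\cite{CM} shows that the symmetry is inner if the degree of the algebroid is
less than $n$. But its symbol does not lie in $\cF_n$.

Section~\ref{upper} proves the upper bound. We lift vector fields to
derivations of a free associative algebra, where right ideals are free
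modules. This gives a Lie algebroid for every foliation of finite
codimension in the module of vector fields, extending \cite{DHKQ}.

Section~\ref{dirac} proves Theorem~\ref{main2}. The constructions follow
the pattern of the Lie bialgebroid of a double Lie algebroid \cite{Mac} and
of the Courant algebroid of a Lie $2$-algebroid \cite{LB}.

Section~\ref{smooth} proves the third part of Theorem~\ref{main}. We build
polynomial foliations with eight generators in a fixed dimension that need
algebroids of arbitrarily large rank, and we patch them, as in
\cite[Lemma 1.3]{AZ}. The rank is detected by a $3$-cocycle like the one in
\cite{LLS}. The problem of killing such a cocycle by a finite-dimensional
extension goes back to Hochschild \cite{Ho}.

Section~\ref{examples} discusses some cases of height $1$.

\subsection*{Notation and conventions}
The field $\K$ is $\R$ or $\C$. We write $\cO$ for the ring of germs of
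smooth or analytic functions at $0\in\K^d$, or for the ring of formal power
series. Its maximal ideal is $\lie m$, and $\cT=\bigoplus_i\cO\partial_i$ is
the module of vector fields. A germ of singular foliation is a finitely
generated submodule of $\cT$ that is closed under the bracket. Vector
bundles and Lie algebroids have finite rank. For a section $c$ of a vector
bundle $K$, the corresponding linear function on $K^*$ is $\ell_c$.

\section{Preliminaries}\label{prelim}
\subsection{Lie $n$-algebroids}
\begin{definition}
A \textbf{Lie $\infty$-algebroid} over $\cO$ is a free graded commutative
$\cO$-algebra $\cC$ on generators $\zeta^a$ of positive degree, finitely
many in each degree, together with a vector field
\[Q=\sum_i\theta_i\partial_i+\sum_aQ^a\partial_{\zeta^a}\]
of degree $1$ with $Q^2=0$. It is a \textbf{Lie $n$-algebroid} if all
generators have degree at most $n$.
\end{definition}
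Let $E_j$ be the free $\cO$-module dual to the generators of degree $j$.
The \textbf{anchor} is $\rho\colon E_1\to\cT$,
$\rho(e)=\sum_i\theta_i(e)\partial_i$, and the \textbf{induced foliation}
is $\rho(E_1)$. Lie $1$-algebroids are Lie algebroids.

Suppose that a smooth or analytic Lie $\infty$-algebroid induces the
foliation generated by $Z_1,\ldots,Z_r$. Taking Taylor series and
complexifying, we get a formal Lie $\infty$-algebroid over $\C$ with the
same ranks. It induces the module generated by the Taylor series of the
$Z_j$. It therefore suffices to prove lower bounds for formal algebroids
over $\C$.

We use the following existence theorem. It was proved for singular
foliations in \cite{LLS} and in general in \cite[Theorem 2.1]{LL}.
\begin{theorem}\label{resolution}
Let $\cL$ be a Lie--Rinehart algebra over $\cO$ with anchor
$\cL\to\cT$, and let $0\to E_n\to\cdots\to E_1\to\cL\to0$ be a resolution
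by free modules of finite rank. Then the $E_j$ carry a Lie $n$-algebroid
structure whose unary bracket is the differential of the resolution and
whose anchor is the composite $E_1\to\cL\to\cT$.
\end{theorem}

\subsection{Lie bialgebroids and their doubles}\label{bialg}
Let $A$ and $U=A^*$ be Lie algebroids, and let $\dr_A$ be the differential
of $A$, which acts on $\Gamma(\bigwedge U)$. The pair is a \textbf{Lie
bialgebroid} if
\begin{equation}\label{compat}
\dr_A[X,Y]_U=\pounds_X\dr_AY-\pounds_Y\dr_AX
\quad\text{for all }X,Y\in\Gamma(U).
\end{equation}
This condition is symmetric in $A$ and $U$ \cite{MX94}. The double
$A\oplus U$ is a Courant algebroid with anchor $\rho_A+\rho_U$ \cite{LWX}.
A Courant algebroid is equivalent to a symplectic NQ-manifold of degree $2$
with the same anchor \cite{Roy}, so its foliation has height at most $2$.

If $A$ is the Lie algebroid of a source simply connected Lie groupoid $G$,
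then $G$ is a Poisson groupoid with Lie bialgebroid $(A,U)$ \cite{MX00}.
When $G$ is seen as a Dirac groupoid, the Courant algebroid in its Manin
pair is $A\oplus U$ \cite[Section 7.2]{Jotz}.

\subsection{A spectral sequence}\label{ss}
Let $\cC$ be the graded symmetric algebra of a positively graded projective
module over a commutative ring $\cC^0$, with a differential $Q$. Let
$\theta_1,\ldots,\theta_d\in\cC^1$ be closed elements that form a basis of
a direct summand. Let $\cN$ be a differential graded $\cC$-module which, as
a graded module, is extended from $\cC^0$. The powers of the ideal
$(\theta_1,\ldots,\theta_d)$ define a finite filtration of $\cN$ by
subcomplexes. Its graded pieces are
$\bigwedge^p(\theta)\otimes\overline\cN$, where
$\overline\cN=\cN/\sum_i\theta_i\cN$. The spectral sequence has
\[E_1^{p,q}={\textstyle\bigwedge^p}(\theta)\otimes H^q(\overline\cN),
\qquad d_1=\sum_i\theta_i\nabla_i,\]
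for certain operators $\nabla_i$ on $H^q(\overline\cN)$. They commute since
$d_1^2=0$, so the rows of $E_1$ are Koszul complexes. Recall that the
Koszul complex of commuting operators is acyclic if one of the operators
is bijective.

\section{A lower bound for the height}\label{lower}
In this section $n\geq2$, $m\geq0$ and
$\cO=\C[[t,y_1,\ldots,y_n,u_1,\ldots,u_m]]$. We set
\[I=(y_1,\ldots,y_n),\qquad \nu y=(y_2,ty_1,0,\ldots,0).\]

\begin{theorem}\label{obstruction}
Let $\cF\subseteq\cT$ be a submodule such that
\begin{enumerate}
\item[(a)] $\cF[1/y_i]=\cT[1/y_i]$ for $i=1,\ldots,n$,
\item[(b)] some $\xi\in\cF$ satisfies $\xi(t)=0$, $\xi(y)=y+\nu y$ and
$\xi(u_j)\in(y,u)$ for all $j$,
\item[(c)] for every $X\in\cF$ there is $f\in\cO$ with
$X(y)\equiv f\cdot(y+\nu y)$ modulo $I^2$.
\end{enumerate}
Then $\cF$ is not induced by a Lie $(n-1)$-algebroid over $\cO$.
\end{theorem}

For the rest of the section we suppose that a Lie $(n-1)$-algebroid
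$(\cC,Q)$ induces $\cF$, and we derive a contradiction.

\subsection{The twisted deformation complex}
Let $\cV$ be the free $\cC$-module on the $\partial_i$ and the
$\partial_{\zeta^a}$, where $\partial_i$ runs through the derivatives in
$t$, $y$ and $u$. Each $\cV^j$ is a free $\cO$-module of finite rank, and
\begin{equation}\label{degrees}
\cV^j=0\quad\text{for }j\leq-n.
\end{equation}
If $M$ is an $\cO$-module with a flat connection, again written
$\partial_i$, then $\cV\otimes_\cO M$ is a complex with the differential
\[V\otimes s\longmapsto[Q,V]\otimes s+\sum_i\theta_iV\otimes\partial_is.\]
We take
\[R=\C((t))[[y,u]],\qquad M=t^{1/2}R.\]
The ring $R$ is the completion of $\cO$ at the prime ideal $(y,u)$, so $M$
is flat over $\cO$. The sequence $y_1,\ldots,y_n$ is regular on $M$.
Moreover $\partial_t$ is bijective on $M$, because only half-integer powers
of $t$ occur.

\begin{proposition}\label{vanishing}
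$H^0(\cV\otimes M)=0$.
\end{proposition}

\begin{proof}
For a nonempty set $J\subseteq\{1,\ldots,n\}$ write
$y_J=\prod_{j\in J}y_j$. We first show that $\cV\otimes M[1/y_J]$ is
acyclic.

The differential of $\overline\cV=\cV/\sum_i\theta_i\cV$ is $\cO$-linear,
since $Qf=\sum_i\theta_i\partial_if$. So $H^q(\overline\cV)$ is a finitely
generated $\cO$-module. Let $\cH^q$ be the coherent sheaf that it defines
on $\Omega=\Spec\cO\setminus V(I)$. The $\theta_i$ are closed, and by (a)
they form a basis of a direct summand of $\cC^1[1/y_J]$. Section~\ref{ss},
applied to $\cV[1/y_J]$, gives commuting operators $\nabla_i$ on
$H^q(\overline\cV)[1/y_J]$. They satisfy
$\nabla_i(fh)=(\partial_if)h+f\nabla_ih$ and are compatible with
enlarging $J$. Hence they define a flat connection on $\cH^q$.

We claim that $\cH^q$ has a basis of horizontal sections. Its torsion
subsheaf is preserved by the connection. The annihilator of this subsheaf
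is therefore a nonzero ideal of $\cO$ that is stable under all
$\partial_i$, and such an ideal contains a unit. So $\cH^q$ is torsion-free
and embeds in some $\cO_\Omega^r$. Since $n\geq2$, we have
$\Gamma(\Omega,\cO_\Omega)=\cO$. It follows that $\Gamma(\Omega,\cH^q)$ is
a finitely generated $\cO$-module with a flat connection. Such a module is
free on horizontal elements \cite[Proposition 8.9]{Katz}. As $\Omega$ is
quasi-affine, $\cH^q$ is the sheaf associated to this module, and the claim
follows.

Now apply Section~\ref{ss} to $\cV\otimes M[1/y_J]$. By flatness of $M$,
\[E_1^{p,q}={\textstyle\bigwedge^p}(\theta)\otimes
H^q(\overline\cV)\otimes_\cO M[1/y_J],\]
and $d_1$ is given by the tensor product connection. By the claim, each row
is a direct sum of copies of the Koszul complex of the operators
$\partial_i$ on $M[1/y_J]$. Since $\partial_t$ is bijective on this module,
$E_2=0$. Thus $\cV\otimes M[1/y_J]$ is acyclic.

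Because $y$ is a regular sequence on $M$, the \v Cech sequence
\[0\to M\to\bigoplus_{|J|=1}M[1/y_J]\to\cdots\to
\bigoplus_{|J|=n}M[1/y_J]\to M'\to0\]
is exact, where $M'$ denotes the last cokernel. It is a sequence of modules
with flat connections. After tensoring with $\cV$ it stays exact, and its
$n$ middle terms become acyclic complexes. Therefore
$H^0(\cV\otimes M)\simeq H^{-n}(\cV\otimes M')$, which vanishes by
\eqref{degrees}.
\end{proof}

\subsection{The cocycle associated to $\xi$}
\begin{proposition}\label{replica}
There is a cocycle $D'\in\cV^0\otimes M$ with $D'(y)=t^{-1/2}\nu y$.
\end{proposition}

\begin{proof}
Choose $e\in E_1$ with $\rho(e)=\xi$, extend it to an $\cO$-linear vector
field $\mathbf i_e\in\cV^{-1}$, and set $D=[Q,\mathbf i_e]$. Then $D$
commutes with $Q$ and acts on $\cO$ as $\xi$.

Let $L=\C((t^{1/r}))$ with $r$ even. Write $S=L[[y,u]]$,
$\lie n=(y,u)S$ and $\cC_S=\cC\otimes_\cO S$. Both $Q$ and $D$ extend to
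$\cC_S$. By (b), $D$ is $L$-linear and preserves $\lie n$. It acts
therefore on the finite-dimensional $L$-vector spaces
$\cC_S^j/\lie n^N\cC_S^j$. Its eigenvalues there are sums of its
eigenvalues on $\lie n/\lie n^2$ and on $\cC^i_S/\lie n\cC^i_S$ for
$1\leq i\leq n-1$. The latter are finitely many elements algebraic over
$\C((t))$. By Puiseux's theorem we can choose $r$ so that they all lie in
$L$.

For $\mu\in L$ let $\phi(\mu)\in\C$ be the coefficient of $t^{1/2}$ in
$\mu$. Define $D_\phi$ on $\cC_S^j/\lie n^N\cC_S^j$ as multiplication by
$\phi(\mu)$ on the generalised $\mu$-eigenspace of $D$. These operators
are compatible as $N$ varies, so they define a continuous $L$-linear
operator on $\cC_S$. The product of generalised eigenvectors for $\mu$ and
$\lambda$ is one for $\mu+\lambda$, and $\phi$ is additive. Hence $D_\phi$
is a derivation, i.e.~$D_\phi\in\cV^0\otimes S$.

Next we show that $D_\phi$ commutes with $Q$. This needs an argument,
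since $Q$ is not $L$-linear. With $\theta=Q(t)$ and $\dot\mu=d\mu/dt$ we
have
\[(D-\mu)Q=Q(D-\mu)+\dot\mu\,\theta.\]
Multiplication by $\dot\mu\,\theta$ commutes with $D$, because
$D\theta=QD(t)=0$. By induction,
\[(D-\mu)^{k+1}Q=Q(D-\mu)^{k+1}+(k+1)\,\dot\mu\,\theta\,(D-\mu)^k.\]
So the map $\cC_S^j/\lie n^{N+1}\cC_S^j\to
\cC_S^{j+1}/\lie n^N\cC_S^{j+1}$ induced by $Q$ sends the generalised
$\mu$-eigenspace into the generalised $\mu$-eigenspace. Since $Q$ is
$\C$-linear and $\phi(\mu)\in\C$, we get $[Q,D_\phi]=0$.

The $L$-span of the $y_i$ is preserved by $D$, which acts there through
the matrix $1+\nu$. The matrix $\nu$ is diagonalisable over $L$, with the
eigenvalues $\pm t^{1/2}$ and, if $n>2$, the eigenvalue $0$. Since
$\phi(1\pm t^{1/2})=\pm1$ and $\phi(1)=0$, we find
$D_\phi(y)=t^{-1/2}\nu y$.

Finally, $S=\bigoplus_{j=0}^{r-1}t^{j/r}R$ as a module with connection, so
$\cV\otimes M$ is a direct summand of the complex $\cV\otimes S$. Let $D'$
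be the component of $D_\phi$ in this summand. It is a cocycle, and
$D'(y)=D_\phi(y)$ because the entries of $t^{-1/2}\nu y$ lie in $M$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{obstruction}]
By Proposition~\ref{vanishing}, the cocycle $D'$ is the coboundary of some
$Y\in\cV^{-1}\otimes M$. For degree reasons $Y$ vanishes on $\cO$. Its
restriction to $\cC^1$ is an element $e'\in E_1\otimes M$, and
\[t^{-1/2}\nu y=D'(y)=Y(Qy)=\rho(e')(y).\]
By (c) there is $f\in M$ with $t^{-1/2}\nu y\equiv f\cdot(y+\nu y)$ modulo
$I^2M$. The first entry of this congruence is
$t^{-1/2}y_2\equiv f\cdot(y_1+y_2)$. Now
$IM/I^2M=\bigoplus_i(M/IM)\,y_i$. The coefficient of $y_1$ gives
$f\equiv0$ modulo $IM$, and the coefficient of $y_2$ gives
$f\equiv t^{-1/2}$. This is a contradiction.
\end{proof}

\section{The Lie algebroid associated to noncommutative vector fields}
\label{upper}
\subsection{The construction}
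Let $P=\K[x_1,\ldots,x_d]$ and let $T=\K\langle X_1,\ldots,X_d\rangle$ be
the free associative algebra. A derivation $D$ of $T$ is freely determined
by the elements $DX_i$. It descends to a polynomial vector field $\bar D$,
and every polynomial vector field arises in this way. Let
$\ev\colon P\otimes T\to P$ be the $P$-algebra morphism with
$X_i\mapsto x_i$. Its kernel $\lie p$ is a two-sided ideal.

For each $i$ fix a set $W_i$ of words in the letters $X_j$, all of the same
positive length. The right ideal $W_iT$ is free on $W_i$. Set
\[\lie d=\{D\in\Der(T)\mid DX_i\in W_iT\text{ for all }i\}.\]
Let $\cK\subseteq P\otimes\lie d$ be the module of $P$-linear derivations
$\kappa$ of $P\otimes T$ with $\kappa X_i\in W_i\lie p$ for all $i$.

\begin{lemma}\label{nc}
Let $\lie g\subseteq\Der(T)$ be a Lie subalgebra that contains $\lie d$
with finite codimension. Assume that
\[D(W_iT)\subseteq W_iT\quad\text{and}\quad\kappa(DX_i)\in W_i\lie p\]
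for all $D\in\lie g$, $\kappa\in\cK$ and all $i$. Then
$(P\otimes\lie g)/\cK$ is a Lie algebroid over $P$, free of rank
$\dim(\lie g/\lie d)+\sum_i|W_i|$. The image of its anchor is generated by
the vector fields $\bar D$ with $D\in\lie g$.
\end{lemma}

\begin{proof}
The action $D\mapsto\bar D$ makes $P\otimes\lie g$ a Lie--Rinehart algebra
over $P$. The anchor of $\kappa\in P\otimes\lie g$ sends $x_i$ to
$\ev(\kappa X_i)$, so the anchor vanishes on $\cK$.

For $D\in\lie g$ let $\hat D=\bar D\otimes1+1\otimes D$. We have
$\ev\circ\hat D=\bar D\circ\ev$. So $\hat D$ preserves $\lie p$, and hence
also $W_i\lie p=(P\otimes W_iT)\,\lie p$. The Lie--Rinehart bracket of $D$
with $\kappa\in\cK$ is the commutator $[\hat D,\kappa]$, and
\[[\hat D,\kappa]X_i=\hat D(\kappa X_i)-\kappa(DX_i)\in W_i\lie p.\]
Thus $\cK$ is an ideal on which the anchor vanishes, and the quotient is a
Lie--Rinehart algebra. As a $P$-module, it is an extension of
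$P\otimes(\lie g/\lie d)$ by
\[(P\otimes\lie d)/\cK=\bigoplus_iW_i(P\otimes T)/W_i\lie p
\simeq\bigoplus_iP^{W_i}.\qedhere\]
\end{proof}

We also need to know when $\cT/\cF$ has \emph{$\lie m$-torsion},
i.e.~nonzero elements killed by a power of $\lie m$.

\begin{lemma}\label{torsion}
Let $\cF\not\subseteq\lie m\cT$ be a germ of singular foliation. Assume
that $\cO$ is Noetherian or that $\cT/\cF$ is finite-dimensional. Then
$\cT/\cF$ has no $\lie m$-torsion.
\end{lemma}

\begin{proof}
Choose $X\in\cF$ and $f\in\lie m$ such that $X(f)$ is a unit. The bracket
with $X$ acts on $\cT/\cF$ and preserves the $\lie m$-torsion submodule
$\Gamma$. Some power $f^j$ with $j\geq1$ kills $\Gamma$. Applying $X$, we
see that $jf^{j-1}X(f)$ kills $\Gamma$, hence so does $f^{j-1}$. By
descending induction, $\Gamma=0$.
\end{proof}

\begin{theorem}\label{cofinite}
A germ of smooth, analytic or formal singular foliation $\cF$ that contains
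$\lie m^N\cT$ for some $N\geq1$ is induced by a Lie algebroid with
polynomial structure functions.
\end{theorem}

\begin{proof}
By Lemma~\ref{torsion}, either $\cF=\cT$ or $\cF\subseteq\lie m\cT$. The
first case is clear. In the second, let each $W_i$ be the set of all words
of length $N$, and set $\lie g=\{D\in\Der(T)\mid\bar D\in\cF\}$. This Lie
algebra contains $\lie d$, which has finite codimension in $\Der(T)$.

For $D\in\lie g$ the elements $DX_i$ have no constant term, so $D$
preserves $W_iT$. The ideal $W_i\lie p$ is two-sided and independent of
$i$, so each $\kappa\in\cK$ maps all of $T$ into it. Hence Lemma~\ref{nc}
applies. By Taylor's formula, $\cF$ is generated by its polynomial
elements. So the Lie algebroid of Lemma~\ref{nc}, with scalars extended to
$\cO$, induces $\cF$.
\end{proof}

\subsection{The heights of analytic foliations}
\begin{theorem}\label{upperbound}
A germ of analytic or formal singular foliation $\cF$ in dimension $d$ has
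height at most $\max(1,d-1)$.
\end{theorem}

\begin{proof}
If $d\leq1$, then $\cF$ is a free module and hence a Lie algebroid. Let
$d\geq2$. We first find a Lie algebroid $B$ with $\cF\subseteq\rho(B)$
such that $\rho(B)/\cF$ has no $\lie m$-torsion.

If $\cF\not\subseteq\lie m\cT$, take $B=\cT$ and use Lemma~\ref{torsion}.
Otherwise $\cF$ preserves $\lie m$, so $\cF+\lie m^N\cT$ is a singular
foliation for each $N\geq1$. By Theorem~\ref{cofinite} it equals $\rho(B)$
for some Lie algebroid $B$. Then $\rho(B)/\cF=\lie m^N(\cT/\cF)$. By the
Artin--Rees lemma, this module has no $\lie m$-torsion for large $N$.

Now $\cL=\rho^{-1}(\cF)\subseteq B$ is a Lie--Rinehart subalgebra with
$\rho(\cL)=\cF$. The module $B/\cL\simeq\rho(B)/\cF$ is zero or has
positive depth. By the Auslander--Buchsbaum formula, its projective
dimension is at most $d-1$. So $\cL$ has projective dimension at most
$d-2$, i.e.~it has a free resolution with $d-1$ terms.
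Theorem~\ref{resolution} concludes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main} (1) and (2)]
Let $\cF_n'$ be the module generated by the $y_iy_j\partial_{y_k}$ and the
$y_i\partial_t$. It is closed under the bracket. It is also normalised by
$\xi$: the bracket of $\xi$ with a quadratic vector field in $y$ is again
quadratic, and
\[[\xi,y_i\partial_t]=\xi(y_i)\partial_t-y_iy_1\partial_{y_2}.\]
So $\cF_n=\cO\xi+\cF_n'$ is a singular foliation. It satisfies (a)--(c) of
Theorem~\ref{obstruction} with $m=0$, so its height is at least $n$ in each
category. By Theorem~\ref{upperbound} it is induced by an analytic Lie
$n$-algebroid. This proves (2).

The product of $\cF_n$ with the full tangent bundle of $\K^m$ also
satisfies (a)--(c). It is induced by the product of a Lie $n$-algebroid
with $T\K^m$, so it has height $n$. Hence each $n$ with $2\leq n\leq d-1$
occurs in dimension $d$, and $\cT$ has height $1$. Together with
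Theorem~\ref{upperbound}, this proves (1).
\end{proof}

\section{The singular foliation associated to a Dirac groupoid}\label{dirac}
\subsection{A Lie algebroid for $\cF_2'$}
Let $P=\R[t,y_1,y_2]$, and write $\hat t,Y_1,Y_2$ for the corresponding
letters of $T$. We apply Lemma~\ref{nc} with $\lie g=\lie d$ and
\[W_t=\{Y_1,Y_2\},\qquad W_{y_1}=W_{y_2}=W_y:=\{Y_iY_j\mid i,j=1,2\}.\]
For any derivation $D$ and $s\in T$ we have
\begin{align*}
D(Y_is)&=(DY_i)s+Y_i\,Ds,\\
D(Y_iY_js)&=(DY_i)Y_js+Y_i(DY_j)s+Y_iY_j\,Ds.
\end{align*}
Moreover $Y_iW_yT\subseteq W_yT\subseteq W_tT$. Hence each $D\in\lie d$
preserves $W_tT$ and $W_yT$, and in particular $\lie d$ is a Lie algebra.
Each $\kappa\in\cK$ maps $T$ into $\lie p$. So the same formulas give
$\kappa(W_tT)\subseteq W_t\lie p$ and $\kappa(W_yT)\subseteq W_y\lie p$.

We obtain a Lie algebroid $B$ of rank $10$ over $P$ that induces $\cF_2'$.
With $I=(y_1,y_2)$, the cokernel of its anchor is $P/I\oplus(P/I^2)^2$,
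which has projective dimension $2$. Therefore $K=\ker\rho\subseteq B$ is a
projective $P$-module of rank $7$. It is free by the Quillen--Suslin
theorem. We use the letters $B$ and $K$ also for the corresponding trivial
vector bundles over $\R^3$. Note that $K\to B$ is fibrewise injective only
where $y\neq0$.

\subsection{The Lie bialgebroid}
Since $\xi$ normalises $\cF_2'$ and $B$ is free, we can choose an
$\R$-linear map $\delta\colon B\to B$ with
\[\delta(fb)=\xi(f)b+f\,\delta b,\qquad\rho(\delta b)=[\xi,\rho(b)].\]
It preserves $K$. Its failure to be a derivation of the bracket,
\[\omega(b,b')=\delta[b,b']-[\delta b,b']-[b,\delta b'],\]
is $P$-bilinear and takes values in $K$.

Let $U$ be the pullback of $B\oplus\R\tau$ to the total space
$K^*\simeq\R^{10}$, where $\tau$ is a new generator. For $b,b'\in B$,
$c\in K$ and $f\in P$ define
\begin{gather*}
\rho_U(b)f=\rho(b)f,\qquad\rho_U(b)\ell_c=\ell_{[b,c]},\qquad
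\rho_U(\tau)=0,\\
[b,b']_U=[b,b']+\ell_{\omega(b,b')}\tau,\qquad[b,\tau]_U=0.
\end{gather*}
Define a derivation $\dr_A$ of degree $1$ of $\Gamma(\bigwedge U)$ by
\[\dr_Af=\xi(f)\tau,\qquad\dr_A\ell_c=c+\ell_{\delta c}\tau,\qquad
\dr_Ab=\tau\wedge\delta b,\qquad\dr_A\tau=0.\]

\begin{proposition}\label{bialgebroid}
These formulas define Lie algebroid structures on $U$ and on $A=U^*$, and
$(A,U)$ is a Lie bialgebroid.
\end{proposition}
The verification is given in the appendix.

\begin{proof}[Proof of Theorem~\ref{main2} (1)]
Let $\tau^*\in\Gamma(A)$ be dual to $\tau$, and let $j\colon B^*\to K^*$ be
the restriction map. The anchor of $\tau^*$ is the linear vector field
$\tilde\xi$ on $K^*$ with $\tilde\xi f=\xi f$ and
$\tilde\xi\ell_c=\ell_{\delta c}$. The anchor of $\beta\in\Gamma(B^*)$ is
the vertical translation by $j(\beta)$. The brackets are
\[[\beta,\beta']=0,\qquad
\langle[\tau^*,\beta],b\rangle=\xi\langle\beta,b\rangle
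-\langle\beta,\delta b\rangle.\]

The vector field $\xi$ is complete. So $\delta$ defines linear flows
$\Phi_s$ on $B^*$ and $K^*$ that cover the flow of $\xi$ and commute with
$j$. Let $G=\R\times(B^*\times_{\R^3}K^*)$. We regard $(s,\beta,\gamma)$ as
an arrow from $\gamma$ to $\Phi_s(\gamma+j\beta)$, and we set
\[(s',\beta',\gamma')\cdot(s,\beta,\gamma)
=(s+s',\beta+\Phi_{-s}\beta',\gamma).\]
This is a Lie groupoid over $K^*$ with contractible source fibres. Its
right-invariant vector fields have the anchors and brackets just listed,
so its Lie algebroid is $A$. By Section~\ref{bialg}, $G$ is a Poisson
groupoid with double $A\oplus U$.

The foliation of the double is generated by $\tilde\xi$, the vector fields
$\rho_U(b)$ and the translations $j(\beta)$. We check the hypotheses of
Theorem~\ref{obstruction} for $n=2$, where $u_1,\ldots,u_7$ are linear
coordinates on the fibres of $K^*$. After inverting $y_i$, the anchor of
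$B$ is surjective. Then $K$ is a direct summand of $B$, so $j$ is
surjective too. This gives (a). The vector field $\tilde\xi$ satisfies (b).
Finally $\rho_U(b)y_i\in I^2$ and $j(\beta)y_i=0$, which gives (c). So the
height is at least $2$, and by Section~\ref{bialg} it equals $2$.
\end{proof}

\subsection{Higher degrees}
\begin{proof}[Proof of Theorem~\ref{main2} (2)]
We work over the ring of analytic germs. The module $\cT/\cF_n'$ is free
over the ring of germs in $t$. The submodule generated by $\xi$ is a direct
summand over this ring, since $I\xi\subseteq\cF_n'$ and the coefficient of
$y_1\partial_{y_1}$ in $\xi$ is $1$. Hence $t$ is not a zero divisor on
$\cT/\cF_n$. By the Auslander--Buchsbaum formula, $\cF_n$ has a free
resolution $0\to E_n\to\cdots\to E_1\to\cF_n\to0$. Let $(\mathcal E,Q)$ be
the Lie $n$-algebroid that Theorem~\ref{resolution} defines on it.

The shifted cotangent bundle $T^*[n]\mathcal E$, with the cotangent lift of
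$Q$, is a symplectic NQ-manifold of degree $n$. In particular it is a Lie
$n$-algebroid. Its coordinates of degree $0$ are $t$, $y$ and the momenta
$u_a$ of the coordinates $\eta^a$ of degree $n$. So its base is $E_n^*$.

The Hamiltonian of $Q$ has degree $n+1$, and $\eta^a$ occurs in it in only
two kinds of terms. In the first, $\eta^a$ is multiplied by a coordinate of
degree $1$ of $\mathcal E$ and by some $u_b$. In the second, it is
multiplied by the momentum of a coordinate of degree $n-1$, with
coefficient given by the map $E_n\to E_{n-1}$. The foliation of
$T^*[n]\mathcal E$ is therefore generated by linear vector fields on
$E_n^*$ that cover the $\rho(e)$, $e\in E_1$, and by the translations along
the image of $E_{n-1}^*\to E_n^*$. The last map is surjective after
inverting $y_i$, since the resolution then splits. So (a)--(c) hold as in
the previous proof, and the height is $n$.
\end{proof}

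\section{A smooth singular foliation of infinite height}\label{smooth}
\subsection{A cocycle that needs many generators}
Let $\lie a=\C^3$ be abelian, with basis $a_1,a_2,a_3$. It acts by
multiplication on $V_N=\C[a_1,a_2,a_3]/(a_1,a_2,a_3)^{N+1}$.

\begin{lemma}\label{rank}
Let $(\overline\cC,Q)$ be a Lie $\infty$-algebroid over a point, with
complex coefficients, and let $r$ be the larger of $\dim\overline\cC{}^1$
and $\dim\overline\cC{}^2$. Let
$\alpha_1,\alpha_2,\alpha_3\in\overline\cC{}^1$ be closed and linearly
independent. If $\alpha_1\alpha_2\alpha_3\otimes1$ is exact in the complex
$(\overline\cC\otimes V_N,\,Q+\sum_i\alpha_ia_i)$, then $N<2r$.
\end{lemma}

\begin{proof}
We first show that for every $\lie a$-module $H$ with $\dim H\leq r$, the
projection induces the zero map
\begin{equation}\label{prozero}
H^p(\lie a,H\otimes V_{k+r})\to H^p(\lie a,H\otimes V_k)
\qquad(p\leq2,\ k\geq0).
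\end{equation}
The module $H$ has a composition series with one-dimensional factors. By
the long exact sequence, it suffices to treat the case $\dim H=r=1$. If
$\lie a$ acts on $H$ by a nonzero character, some $a_i$ is bijective on
$H\otimes V_k$, and all cohomology vanishes. Let $H$ be trivial. The Koszul
complex of $\C[a_1,a_2,a_3]$ is exact in degrees $p\leq2$, and its
differential raises the polynomial degree by one. So $H^p(\lie a,V_{k+1})$
is concentrated in polynomial degree $k+1$, and it maps to zero. This
proves \eqref{prozero}.

Now use Section~\ref{ss} for the elements $\alpha_i$. With
$H^q=H^q(\overline\cC/(\alpha_1,\alpha_2,\alpha_3))$, the spectral sequence
of $\overline\cC\otimes V_k$ has
\[E_2^{p,q}(k)=H^p(\lie a,H^q\otimes V_k),\]
naturally in $k$. Here $H^0$ is the trivial module $\C$, and
$\dim H^1,\dim H^2\leq r$.

Suppose that $N\geq2r$. By projection, the cocycle
$z=\alpha_1\alpha_2\alpha_3\otimes1$ is exact for $k=2r$. Its class in
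$E_3^{3,0}(2r)$ is then the image under $d_3$ of an element of
$E_3^{0,2}(2r)\subseteq E_2^{0,2}(2r)$. By \eqref{prozero}, the class of
$z$ in $E_3^{3,0}(r)$ is zero. So its class in $E_2^{3,0}(r)$ is the image
under $d_2$ of an element of $E_2^{1,1}(r)$. By \eqref{prozero} again, $z$
is zero in $E_2^{3,0}(0)=\bigwedge^3\lie a^*$. This is false.
\end{proof}

\subsection{Polynomial foliations with eight generators}
On the ring $P=\R[x_0,\ldots,x_3,y_0,\ldots,y_3,z_1,z_2,z_3,h]$ consider
the commuting, locally nilpotent derivations
\[X_i=x_i\partial_{x_0}+y_i\partial_{y_0}+h\partial_{z_i},\qquad i=1,2,3.\]
We use the following formula. Let a derivation $X$ act on $P$ and,
compatibly, on a $P$-module. If $Xz=c$ and $Xc=0$ in $P$, and if $X^ke=0$
in the module, then
\begin{equation}\label{primitive}
c^ke=X\Bigl(\sum_{j=0}^{k-1}\frac{(-1)^j}{(j+1)!}\,
c^{k-1-j}z^{j+1}X^je\Bigr).
\end{equation}
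Indeed, the right-hand side is a telescoping sum.

Fix $N\geq1$ and set $p_j=x_jy_1-x_1y_j$. Then $p_1=0$ and $X_ip_0=p_i$.
The space $W$ with basis $(w_1,\ldots,w_4)=(x_1^N,p_0,p_2,p_3)$ is
therefore stable under the $X_i$. Let $\pi\colon P\otimes W\to P$ be the
multiplication map. Since $p_0$ divides $(x_0y_1)^N-(x_1y_0)^N$, there is
$w\in P\otimes W$ with $\pi(w)=x_0^Ny_1^N$.

Choose $k$ so that $X_1^k$ kills $x_0^N$ and $w$. Apply \eqref{primitive}
to $X_1$, with $(z,c)=(z_1,h)$ and with $(z,c)=(y_0,y_1)$. We get $e\in P$
and $w'\in P\otimes W$ such that
\[X_1e=h^kx_0^N,\qquad X_1w'=y_1^kw.\]
The polynomial
\[g=y_1^{N+k}e-h^k\pi(w')\]
then satisfies $X_1g=0$. Apply \eqref{primitive} to $X_2$ and $g$, with
$(z,c)=(z_2,h)$, and multiply the result by $h$. Since $X_1$ kills $z_2$,
$h$ and all $X_2^jg$, we get an integer $l\geq1$ and $\psi\in hP$ with
\[X_1\psi=0,\qquad X_2\psi=h^lg.\]

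Add a coordinate $v$, and let $\cG_N$ be the module on $\R^{13}$ generated
by the eight vector fields
\begin{equation}\label{GN}
X_1,\quad X_2,\quad X_3+\psi\partial_v,\quad h^ly_1^{N+k}\partial_v,
\quad h^{l+k}w_j\partial_v\quad(j=1,\ldots,4).
\end{equation}
The only possibly nonzero bracket among the first three is
$h^lg\partial_v$, which is a combination of the last five. The last five
commute, and their linear span is preserved by the first three. So $\cG_N$
is a singular foliation with polynomial structure functions.

\begin{proposition}\label{bigrank}
If a formal Lie $\infty$-algebroid $(\cC,Q)$ induces $\cG_N$ at the origin,
then $\cC^1$ or $\cC^2$ has rank greater than $N/2$.
\end{proposition}

\begin{proof}
We may work over $\C$. Express the anchors of a basis of $E_1$ in the
generators \eqref{GN}. This gives $\alpha_i,\gamma,\gamma_j\in\cC^1$ with
\[Qf=\sum_i\alpha_iX_if\quad(f\in P),\qquad
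Qv=\psi\alpha_3+h^ly_1^{N+k}\gamma+h^{l+k}\sum_jw_j\gamma_j.\]
From $Qh=0$ and $Qz_i=h\alpha_i$ we get $Q\alpha_i=0$. Each of the first
three generators is the anchor of an element of $E_1$. By $Qz_i=h\alpha_i$,
these three elements are dual to $\alpha_1,\alpha_2,\alpha_3$. So the
$\alpha_i$ are linearly independent at the origin.

We have $Q(\psi\alpha_3)=h^lg\,\alpha_2\alpha_3$ and $Qw_j\in W\cC^1$.
Hence the equation $Q^2v=0$, divided by $h^l$, gives
\[y_1^{N+k}\bigl(e\,\alpha_2\alpha_3+Q\gamma\bigr)\in h^kW\cC^2.\]
Since $h$ and $y_1$ are coprime, $e\,\alpha_2\alpha_3+Q\gamma=h^k\eta$ for
some $\eta\in\cC^2$. Using $X_1e=h^kx_0^N$, we find
\begin{equation}\label{eta}
Q\eta=x_0^N\alpha_1\alpha_2\alpha_3,\qquad y_1^{N+k}\eta\in W\cC^2.
\end{equation}

Let $f$ be a coefficient of $\eta$ in a basis of $\cC^2$, evaluated at
$z=h=v=0$. Write $f=\sum f_{ab}$, where $f_{ab}$ has degree $a$ in $x$ and
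degree $b$ in $y$. The substitution $x=\lambda y$ kills the $p_j$ and sends
$x_1^N$ to $\lambda^Ny_1^N$. So by \eqref{eta}, $f(\lambda y,y)$ is
divisible by $\lambda^N$. The part of $f(\lambda y,y)$ that has degree $a$
both in $\lambda$ and in $y$ is $\lambda^af_{a0}(y)$. Hence $f_{a0}=0$ for
$a<N$.

The ideal $(y,z,h,v)\cC$ is preserved by $Q$. We have just shown that,
modulo this ideal, $\eta$ vanishes to order $N$ in $x$. Now take the terms
of order $N$ in the first equation of \eqref{eta}. Let
$\overline\cC=\cC/\lie m\cC$, and let $S^N$ be the space of forms of degree
$N$ in $x_0,\ldots,x_3$. We find that
$\alpha_1\alpha_2\alpha_3\otimes x_0^N$ is exact in
\[\Bigl(\overline\cC\otimes S^N,\ Q+\sum_i\alpha_i\,x_i\partial_{x_0}\Bigr).\]
With $a_i$ acting as $x_i\partial_{x_0}$, the module $S^N$ is isomorphic to
$V_N$, and $x_0^N$ corresponds to $1$. Lemma~\ref{rank} finishes the proof.
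\end{proof}

\subsection{Patching}
\begin{proof}[Proof of Theorem~\ref{main} (3)]
Write $Z_1^N,\ldots,Z_8^N$ for the generators \eqref{GN}, and
$[Z^N_a,Z^N_b]=\sum_cf^{N,c}_{ab}Z_c^N$ with polynomials $f^{N,c}_{ab}$.
Choose bump functions $\chi_N(s)$ on $\R$ with pairwise disjoint supports
and with $\chi_N(1/N)\neq0$. Rescale them so that all $\chi_NZ_a^N$ and
$\chi_Nf^{N,c}_{ab}$ have $C^N$-norm at most $2^{-N}$ on the ball of radius
$N$ in $\R^{13}\times\R$. Then
\[Z_a=\sum_N\chi_NZ_a^N\qquad\text{and}\qquad
f_{ab}^c=\sum_N\chi_Nf_{ab}^{N,c}\]
are smooth on $\R^{14}$. Since each $Z^N_a$ kills $s$, we have
$[Z_a,Z_b]=\sum_cf_{ab}^cZ_c$. So $Z_1,\ldots,Z_8$ generate a smooth
singular foliation $\cG$.

Suppose that a smooth Lie $\infty$-algebroid $(\cC,Q)$ induces $\cG$ on a
connected neighbourhood of the origin. Then $Qs=0$, so it restricts to the
hyperplanes $s=1/N$. For large $N$, its Taylor expansion along such a
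hyperplane at $(0,1/N)$ is a formal Lie $\infty$-algebroid that induces
$\cG_N$. The ranks of $\cC^1$ and $\cC^2$ do not depend on $N$. This
contradicts Proposition~\ref{bigrank}.
\end{proof}

\section{Examples}\label{examples}
\subsection{Presymplectic groupoids and multiplicative distributions}
The doubles in these two cases are computed in \cite[Section 7]{Jotz}. For
a presymplectic groupoid over $M$ the double is $TM\oplus T^*M$, whose
foliation is that of $TM$. For a multiplicative distribution it is
$\bar A\oplus\bar A^*$, where $\bar A$ is a Lie algebroid and $\bar A^*$
has the zero anchor. Its foliation is that of $\bar A$. So among the three
basic classes of Dirac groupoids, only Poisson groupoids can give height
$2$, and by Theorem~\ref{main2} they do.

\subsection{Vector fields that vanish to a given order}
For $\cF=\lie m^N\cT$ we can take $\lie g=\lie d$ in Lemma~\ref{nc}. This
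gives a Lie algebroid of rank $d^{N+1}$ and recovers the existence theorem
of \cite{DHKQ}. For $N=1$ it is the action Lie algebroid of
$\lie{gl}_d$.

\subsection{Finite jets}
Let $\cF\subseteq\lie m\cT$ be any germ of analytic singular foliation. By
Theorem~\ref{cofinite}, each of the foliations $\cF+\lie m^N\cT$ has height
$1$. By Krull's theorem their intersection is $\cF$. For $\cF=\cF_n$ this
intersection has height $n$. Hence no finite jet of $\cF_n$ obstructs the
existence of a Lie algebroid.

\appendix
\section{Proof of Proposition~\ref{bialgebroid}}
Throughout, $b,b',b''\in B$, $c,c'\in K$ and $f\in P$. All structure
functions are polynomial, so it suffices to work with polynomial sections.

\emph{The Lie algebroid $U$.} Since $\rho(K)=0$, the bracket defines a
representation of $B$ on $K$. So $\rho_U$ defines an action of $B$ on
$K^*$. Up to sign, $\omega$ is the Chevalley--Eilenberg coboundary of
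$\delta$ for the adjoint representation of the real Lie algebra $B$.
Therefore
\[\sum_{\rm cyclic}\bigl(\omega(b,[b',b''])+[b,\omega(b',b'')]\bigr)=0.\]
This is the $\tau$-component of the Jacobi identity of $U$. The other
component is the Jacobi identity of $B$.

\emph{The Lie algebroid $A$.} The Leibniz rule for $\delta$ shows that
$\dr_A$ is well defined. Clearly $\dr_A^2$ vanishes on $f$, $b$ and $\tau$,
and
\[\dr_A^2\ell_c=\tau\wedge\delta c+\delta c\wedge\tau=0.\]

\emph{Compatibility.} For sections $X,Y$ of $U$ and functions $g,g'$ on
$K^*$ set
\begin{align*}
\Delta(X,Y)&=\dr_A[X,Y]_U-\pounds_X\dr_AY+\pounds_Y\dr_AX,\\
\Delta(X,g)&=\dr_A(\rho_U(X)g)-\pounds_X\dr_Ag+\mathbf i_{\dr_Ug}\dr_AX,\\
\Delta(g,g')&=\rho_U(\dr_Ag)g'+\rho_U(\dr_Ag')g.
\end{align*}
The Leibniz rules give
\begin{align*}
\Delta(X,gY)&=g\,\Delta(X,Y)+\Delta(X,g)\wedge Y,\\
\Delta(g'X,g)&=g'\Delta(X,g)+\Delta(g,g')X.
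\end{align*}
Moreover $\Delta(X,Y)$ is skew-symmetric, and $\Delta(X,g)$ and
$\Delta(g,g')$ are derivations in their function arguments. So it suffices
to check that the three expressions vanish on generators.

We have $\Delta(f,f')=0$, $\Delta(\ell_c,f)=\rho(c)f=0$ and
$\Delta(\ell_c,\ell_{c'})=\ell_{[c,c']+[c',c]}=0$. The section $\tau$ is
central, is closed and has zero anchor, so $\Delta(\tau,\cdot)=0$. The
remaining cases are
\begin{align*}
\Delta(b,f)&=\bigl([\xi,\rho(b)]-\rho(\delta b)\bigr)(f)\,\tau=0,\\
\Delta(b,\ell_c)&=[b,c]+\ell_{\delta[b,c]}\tau
-\bigl([b,c]+\ell_{\omega(b,c)}\tau+\ell_{[b,\delta c]}\tau\bigr)
-\ell_{[\delta b,c]}\tau=0,\\
\Delta(b,b')&=\tau\wedge\delta[b,b']+\omega(b,b')\wedge\tau
-\tau\wedge[b,\delta b']-\tau\wedge[\delta b,b']=0.
\end{align*}
The first holds by the choice of $\delta$, and the last two hold by the
definition of $\omega$. This proves \eqref{compat}.\qed

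\end{document}
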